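\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\Lb}{\underline L}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\X}{\mathcal X}\newcommand{\G}{\mathcal G}
\newcommand{\Hess}{\operatorname{Hess}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Null-form wave equations on short-range backgrounds]
{Global existence of null-form wave equations on short-range backgrounds without asymptotic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

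\begin{document}

\begin{abstract}
We prove small data global existence for quasilinear wave systems with the null condition on $\R^{1+3}$, when the coefficients and their derivatives approach the flat ones like $\jb{x}^{-\rho}$ with $\rho>1$. No derivative is required to decay faster. The result covers every non-trapping Riemannian metric in this class and every small time-dependent perturbation. It fails for $\rho=1$. We also show that the classical $t^{-1}$ decay is false in this class when $\rho<5/4$.
\end{abstract}

\keywords{null condition; short-range perturbation; non-trapping metric; local energy estimates}
\subjclass[2020]{35L72, 58J45, 35L05}
\maketitle

\section{Introduction}

Let $P$ be a wave operator with variable coefficients on $\R^{1+3}$. We study small solutions $u=(u^1,\dots,u^M)$ of
\begin{equation}\label{pde}
\begin{cases}
Pu^I=N^I(u):=Q^{I,\al\be\ga}_{JK}\pa_\al u^J\pa_\be\pa_\ga u^K+S^{I,\al\be}_{JK}\pa_\al u^J\pa_\be u^K,\\
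u(0)=u_0,\quad \pa_tu(0)=u_1 .
\end{cases}
\end{equation}
Our aim is to find how flat $P$ has to be at infinity for the null condition to give global solutions.

For $P=\Box=\pa_t^2-\Delta$, quadratic terms can cause blow-up from arbitrarily small data \cite{J}. Christodoulou \cite{Ch} and Klainerman \cite{Kl} proved that the null condition prevents this. See \cite{ST} for systems with several speeds, and \cite{PS,FM,ZZ} for other proofs.

Wang and Yu \cite{WY} extended the result of \cite{ST} to small static perturbations of the Euclidean metric whose derivatives of order $j$ are $O(\jb x^{-\rho-j})$, with $\rho>1$. They asked about general non-trapping metrics and about time-dependent metrics. For a single speed much is now known. Yang \cite{Y1,Y2} treated small time-dependent metrics. Luk \cite{Lu}, Looi and Tohaneanu \cite{LT}, Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT}, and Hintz \cite{Hi} treated large backgrounds, which may have long-range terms and black holes.

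As far as we know, all results on curved backgrounds commute the equation with the rotations. They therefore need the coefficients to keep their decay when rotations are applied to them. This excludes a wave speed such as $1+\jb x^{-3/2}\sin x^1$, and any typical inhomogeneity that varies on a fixed length scale. Local energy estimates, in contrast, need only integrable decay of the coefficients and their first derivatives \cite{MS,HWY}. The closest work without rotations is that of Anderson and Zbarsky \cite{AZ}. They commute only with translations and allow null forms with arbitrary bounded coefficients, but they take $P=\Box$.

We show that no symmetry at infinity is needed. Integrable decay is enough, although the solutions then need not decay at the classical rate.

We write $(x^0,\dots,x^3)=(t,x)$, $r=|x|$, $\omega=x/r$, $\pa=(\pa_t,\nabla)$ and $\jb x=(1+r^2)^{1/2}$. Repeated indices are summed, and Greek letters also denote multi-indices. The symbol $\pa^{\le k}f$ stands for all derivatives of $f$ of order at most $k$. Let
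\[
P=\Box+h^{\al\be}(t,x)\pa_\al\pa_\be+b^\al(t,x)\pa_\al ,\qquad h^{\al\be}=h^{\be\al}.
\]
All coefficients are real and smooth. We assume that there are constants $Q_\infty,S_\infty$ such that, for every $\ga$,
\begin{equation}\tag{H1}\label{H1}
|\pa^\ga h|+|\pa^\ga b|+|\pa^\ga(Q-Q_\infty)|+|\pa^\ga(S-S_\infty)|\le C_\ga\jb x^{-\rho}.
\end{equation}
The exponent does not depend on $\ga$. Since \eqref{H1} weakens as $\rho$ decreases, we take $\rho\le3/2$. The symmetry and null conditions are
\begin{gather}
Q^{I,\al\be\ga}_{JK}=Q^{I,\al\ga\be}_{JK}=Q^{K,\al\be\ga}_{JI},\label{sym}\\
(Q_\infty)^{I,\al\be\ga}_{JK}\xi_\al\xi_\be\xi_\ga=(S_\infty)^{I,\al\be}_{JK}\xi_\al\xi_\be=0
\quad\text{if }\xi_0^2=\xi_1^2+\xi_2^2+\xi_3^2.\label{null}
\end{gather}
For time-dependent operators we require smallness, in the form
\begin{equation}\tag{H2}\label{H2}
|h|+|\pa h|+|b|\le\delta\jb x^{-\rho}.
\end{equation}
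For static operators we require only local energy decay, and derivatives may be lost. That is, for some $s\in(1/2,\rho/2)$ and $\ell\ge0$, uniformly in $T$,
\begin{equation}\tag{H3}\label{H3}
\|\jb x^{-s}\pa z\|_{L^2([0,T]\times\R^3)}\le C\|\jb x^{s}\pa^{\le\ell}Pz\|_{L^2([0,T]\times\R^3)}
\end{equation}
for all smooth $z$ that vanish for $t\le0$ and have bounded support in $x$.

Our main result is the following.

\begin{theorem}\label{main}
Let $1<\rho\le3/2$, $1/2<\mu<\rho-1/2$ and $\mu_0>\mu$. Assume \eqref{H1}, \eqref{sym}, \eqref{null} and one of the following:
\begin{itemize}
\item[(a)] \eqref{H2} holds with $\delta$ small, depending only on $\rho,\mu,\mu_0$;
\item[(b)] $P=\pa_t^2-\Delta_g$, where $g$ is any non-trapping Riemannian metric on $\R^3$;
\item[(c)] $P=\pa_t^2-\Delta_g$, where $g$ is any Riemannian metric on $\R^3$ satisfying \eqref{H3}.
\end{itemize}
Then there are $n\in\mathbb N$ and $\ep_0,C>0$ such that, for Schwartz data with
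\[
\ep:=\|\jb x^{\mu_0}\nabla^{\le n}(\nabla u_0,u_1)\|_{L^2}\le\ep_0,
\]
problem \eqref{pde} has a unique global smooth solution. It satisfies
\[
\|\pa\pa^{\le n}u(t)\|_{L^2}\le C\ep,\qquad |\pa u(t,x)|\le C\ep(1+t+r)^{-\mu}.
\]
Moreover $\|\pa(u-u_+)(t)\|_{L^2}\to0$ as $t\to\infty$, for some solution of $\Box u_+=0$.
\end{theorem}

The condition $\rho>1$ cannot be relaxed, even to the endpoint. Let $m$ be the Minkowski metric, with $\Box_m=\Box$.

\begin{theorem}\label{sharp}
For every small $\delta>0$ there is a smooth Lorentzian metric $g$ with
\[
|\pa^\ga(g-m)|\le C_\ga\delta\jb x^{-1},\qquad C_\ga\text{ independent of }\delta,
\]
such that $\Box_gu=g^{\al\be}\pa_\al u\pa_\be u$ has solutions that blow up in finite time and have arbitrarily small Schwartz data. The metric is conformal to $m$, and so it is non-trapping.
\end{theorem}

The usual proofs rest on the bound $|\pa u|\les t^{-1}$. Under \eqref{H1} this bound is false, already for the linear equation.

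\begin{theorem}\label{slow}
Let $1<\rho<5/4$ and $\delta>0$, and fix non-zero data in $C_0^\infty(\R^3)$. There is an operator $P=(1+h)\pa_t^2-\Delta$ satisfying \eqref{H1} and \eqref{H2} for which the solution of $Pu=0$ has $\sup_{t,x}t|\pa_tu|=\infty$.
\end{theorem}

To prove Theorem \ref{main} we commute $P$ only with translations, and we control a weighted $L^2$ norm of $\Box u$. Proposition \ref{flat} turns this norm into weighted energy and Strichartz estimates for $u$. These replace the missing pointwise decay. Away from the time axis, $(\Box-P)u$ then obeys a better bound than the one assumed, by a small power of $t+r$, precisely when $\rho>1$. Near the axis the same gain comes from local energy decay and Huygens' principle. The gain pays for the derivatives that are lost.

Several tools are borrowed. We use the ghost weight of Alinhac \cite{Al}, and the scaling multiplier, which corresponds to the case $p=1$ of the estimates of Dafermos and Rodnianski \cite{DR}. As in \cite{AZ}, we recover derivatives by interpolation with the highest energy. Theorem \ref{sharp} combines Nirenberg's exponential transformation with parametric resonance. Related uses of the latter are in \cite{CPR,NY}.

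\begin{remark}
For a single speed, cases (a) and (b) answer both questions of \cite{WY}, in a class of metrics much larger than the one considered there. Case (c) allows trapping. Null forms built from $g$ instead of $m$ satisfy \eqref{H1}.
\end{remark}

\begin{remark}
We do not treat distinct speeds or long-range terms, so Theorem \ref{main} does not contain the results quoted above. The example in Theorem \ref{sharp} is time-dependent, and we make no claim of optimality among static metrics.
\end{remark}

\section{Preliminaries}

Mixed norms $L^qL^p$ are taken over $[0,T]\times\R^3$, and no constant depends on $T$. We write $\Box^{-1}F$ for the solution of $\Box w=F$ with zero data at $t=0$. Put
\[
\tau=(1+t^2+r^2)^{1/2},\qquad\tau_-=\jb{t-r},\qquad d=\min(\jb r,\tau_-).
\]

\subsection{Estimates for null forms}
Let $Z$ be the family of vector fields $\pa_\al$, $\Omega_{ij}=x^i\pa_j-x^j\pa_i$, $t\pa_i+x^i\pa_t$ and $t\pa_t+r\pa_r$. They are never commuted with $P$. Set
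\[
\db=\tau^{-1}Z,\qquad\tn=\nabla+\omega\pa_t,\qquad\xi=(1,-\omega).
\]
The usual identities for $Z$ (see \cite[Chapter VI]{Ho}), and the fact that $[\pa,Z]$ is a translation, give
\begin{equation}\label{good}
|\db f|\approx|\tn f|+\frac{\tau_-}{\tau}|\pa f|,\qquad|\pa^{\le k}\db f|\approx|\db\pa^{\le k}f| .
\end{equation}
Note also that $\jb x^{-1}+\jb t^{-1}\les\tau_-/\tau$.

\begin{lemma}\label{nf}
Let $A$ be $Q^I_{JK}$ or one of its derivatives, with $\al,\be,\ga$ in any order. Then
\begin{align*}
|A^{\al\be\ga}\pa_\al f\,\pa_\be\pa_\ga g|&\les|\db f||\pa^2g|+|\pa f||\db\pa g|,\\
|A^{\al\be\ga}\pa_\al f\,\pa_\be g\,\xi_\ga|&\les|\db f||\pa g|+|\pa f||\db g|,\\
|A^{\al\be\ga}\pa_\al f\,\pa_\be g\,\pa_\ga g'|&\les(|\db f||\pa g|+|\pa f||\db g|)|\pa g'|+|\pa f||\pa g||\db g'|.
\end{align*}
The second bound also holds for $A^{\al\be}\pa_\al f\pa_\be g$, if $A$ is $S^I_{JK}$ or one of its derivatives. In particular
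\begin{equation}\label{Nbound}
|\pa^\al N(u)|\les\sum_{|\be|+|\ga|\le|\al|+1}|\db\pa^\be u||\pa\pa^\ga u|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\pa_\al=\xi_\al\pa_t+O(\tn)$ in each factor. The term without $\tn$ has coefficient $A^{\al\be\ga}\xi_\al\xi_\be\xi_\ga$ or $A^{\al\be}\xi_\al\xi_\be$. This is $O(\jb x^{-\rho})=O(\tau_-/\tau)$, by \eqref{null} and \eqref{H1}. Now use \eqref{good}.
\end{proof}

\subsection{Local energy estimates}
We recall the flat estimate \cite{MS,MT}. If $\Box w$ is supported in $r\le D$, with $D\ge1$, then
\begin{equation}\label{LE0}
\|\pa w\|_{L^\infty L^2}+\sup_{A\ge1}A^{-1/2}\|\pa w\|_{L^2L^2(r\le A)}\les\|\pa w(0)\|_{L^2}+D^{1/2}\|\Box w\|_{L^2L^2}.
\end{equation}
By dyadic summation, $\Box$ satisfies \eqref{H3} with $\ell=0$ for every $s>1/2$.

Let $G^{\be\ga}=G^{\ga\be}$ be symmetric matrices and let $\X=X^\la\pa_\la+c$. Then
\begin{equation}\label{div}
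\begin{split}
G^{\be\ga}\pa_\be\pa_\ga v\cdot\X v={}&\pa_\ga(G^{\be\ga}\pa_\be v\cdot\X v)-\tfrac12\pa_\la(X^\la G^{\be\ga}\pa_\be v\cdot\pa_\ga v)\\
&-(\pa_\ga G^{\be\ga})\pa_\be v\cdot\X v+\tfrac12\pa_\la(X^\la G^{\be\ga})\,\pa_\be v\cdot\pa_\ga v\\
&-G^{\be\ga}\pa_\be v\cdot\big((\pa_\ga X^\la)\pa_\la v+c\,\pa_\ga v+(\pa_\ga c)v\big).
\end{split}
\end{equation}
The next lemma is a version of the estimates in \cite{MS,HWY}.

\begin{lemma}\label{LEsmall}
Assume \eqref{H2} with $\delta$ small. Let $s=(1+\rho)/4$, $f=1-(1+r)^{1-2s}$ and $\X_0=C_*\pa_t+f\pa_r+f/r$, with $C_*$ large. Then
\[
\|\pa v\|^2_{L^\infty L^2}+\big\|\jb x^{-s}\big(|\pa v|+\jb x^{-1}|v|\big)\big\|^2_{L^2L^2}
\les\|\pa v(0)\|_{L^2}^2+\sup_{T'\le T}\Big|\int_0^{T'}\!\!\int Pv\cdot\X_0v\Big|.
\]
\end{lemma}

\begin{proof}
Integrating $\Box v\cdot\X_0v$ gives boundary terms, which are comparable to the energy by Hardy's inequality, and the bulk term
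\[
\frac{f'}2(|\pa_tv|^2+|\pa_rv|^2)+\Big(\frac fr-\frac{f'}2\Big)\frac{|\nabla_\omega v|^2}{r^2}-\frac{f''}{2r}|v|^2 .
\]
Since $f/r\ge f'$, this is $\gtrsim\jb x^{-2s}(|\pa v|^2+\jb x^{-2}|v|^2)$. By \eqref{div} with $G=h$, the terms with $h$ and $b$ contribute $O(\delta)$ times the left side, because $2s<\rho$.
\end{proof}

In the appendix we prove that (b) implies \eqref{H3}, so (b) is contained in (c). In both (a) and (c) there are $s\in(1/2,\rho/2)$ and $\ell$ such that, for $z$ as in \eqref{H3},
\begin{equation}\label{LE2}
\|\jb x^{-s}\pa\pa^{\le1}z\|_{L^2L^2}\les\|\jb x^s\pa^{\le\ell}Pz\|_{L^2L^2}.
\end{equation}
In case (a), apply Lemma \ref{LEsmall} to $z$ and to $\pa z$, and take $\ell=1$. In case (c), apply \eqref{H3} to $z$ and to $\pa_tz$, use the elliptic estimate for $\Delta_g$ on unit balls, and increase $\ell$ by one. We fix these $s$ and $\ell$.

\subsection{Weighted decay estimates}
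Let $\|F\|_{Y_\nu}=\|\tau^\nu d^{1/2}F\|_{L^2L^2}$. With $\kappa=(\mu-1/2)^2/4$, define
\begin{align*}
\|u\|_{X_\mu}={}&\|\tau_-^\mu\pa u\|_{L^\infty L^2}+\|\tau^\mu\db u\|_{L^\infty L^2}+\|\tau^\mu\jb x^{-1/2}\pa u\|_{L^2L^2(r\le t/2)}\\
&+\|\tau^\mu\pa u\|_{L^\infty L^\infty}+\|\tau^\mu\db u\|_{L^2L^\infty}+\|\tau^\kappa\tau_-^{1/2+\kappa}\pa u\|_{L^2L^\infty}.
\end{align*}

\begin{proposition}\label{flat}
If $1/2<\mu<\nu<1$ and $u$ has Schwartz data, then
\begin{equation}\label{XY}
\|u\|_{X_\mu}\les\|\jb x^\nu\pa\nabla^{\le3}u(0)\|_{L^2}+\|\nabla^{\le3}\Box u\|_{Y_\nu}.
\end{equation}
If the right side is finite for $T=\infty$, then $u$ approaches a free wave in the energy norm.
\end{proposition}

\begin{proof}
\emph{Step 1: decomposition.} Extend $F=\Box u$ by zero for $t>T$. Take a partition of unity on $t\ge0$ whose members $\chi$ have uniformly bounded derivatives and are supported where $R/2\le\tau\le2R$ and $d\approx D$. Here $R$ is dyadic, and there are $O(\log2R)$ members for each $R$. We arrange that each support is of one of two types:
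\[
\text{(I)}\quad|t-r|\le D\le R/100\ \text{ and }\ t\ge R/4;\qquad\qquad\text{(II)}\quad r\les D.
\]
Then $u$ is the sum of the waves $w=\Box^{-1}(\chi F)$ and of the free waves $w$ whose data are those of $u$ cut off to $\jb x\approx R$. We count the latter as type (II).

For a source piece let $a=D^{1/2}\|\tilde\chi F\|_{L^2H^3}$, where $\tilde\chi$ is a slightly wider cutoff. For a data piece let $a=\|\pa w(0)\|_{H^3}$. If the right side of \eqref{XY} equals $1$, then $a\les R^{-\nu}$; for data pieces this uses Hardy's inequality. Each $w$ is free for $t\ge2R$. By Huygens' principle,
\begin{equation}\label{huy}
\tau\gtrsim R\quad\text{and}\quad\tau_-\les R\qquad\text{on the support of }w.
\end{equation}
We claim that, for $A\ge1$, $2<q<\infty$ and $\eta>0$,
\begin{gather}
\|\tau_-^{1/2}\pa\nabla^{\le3}w\|_{L^\infty L^2}\les R^{1/2}a,\qquad
\|(|Z\nabla^{\le3}w|+|\nabla^{\le3}w|)\|_{L^\infty L^2}\les Ra,\label{A1}\\
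\|\pa w\|_{L^2L^2(r\le\min(A,t/2))}\les A^{1/2}a,\label{A2}\\
\|Zw\|_{L^qL^\infty}\les Ra,\qquad\|\tau_-^{1/2}\pa w\|_{L^qL^\infty}\les R^{1/2}a\log2R,\label{A3}\\
|\pa w|\les\tau^{-1+\eta}Ra.\label{A4}
\end{gather}

\emph{Step 2: proof of \eqref{A1}.} Since $\nabla$ commutes with $\Box$, it suffices to estimate $w$ itself, using only the $L^2$ norm of the source or the energy of the data. For a free wave, $\|Zw(t)\|_{L^2}+\|w(t)\|_{L^2}$ is comparable to a conserved quantity, the sum of the energy and the conformal energy \cite[Section 6.3]{Ho}. So the second bound is needed only for $t\le2R$. For type (II), both bounds then follow from \eqref{LE0}, \eqref{huy} and Hardy's inequality.

For type (I), put $t'=t+2D$, $p_\pm=t'\pm r$, $\psi=rw$, $L=\pa_t+\pa_r$ and $\Lb=\pa_t-\pa_r$. The source lies in $D\le p_-\le3D$, and $w$ is supported in $p_-\ge D$. Multiply
\[
L\Lb\psi-r^{-2}\Delta_\omega\psi=r\chi F
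\]
by $p_-\Lb\psi+p_+L\psi$. Up to a divergence on the sphere, the left side becomes $\pa_te+\pa_rj$, where
\begin{align*}
e&=\tfrac12p_-(\Lb\psi)^2+\tfrac12p_+(L\psi)^2+t'r^{-2}|\nabla_\omega\psi|^2,\\
j&=\tfrac12p_-(\Lb\psi)^2-\tfrac12p_+(L\psi)^2+r^{-1}|\nabla_\omega\psi|^2.
\end{align*}
We have $j=0$ at $r=0$. The flux through a cone $p_-=\text{const}$ is $e-j\ge p_+(L\psi)^2$. Hence
\[
\mathcal M:=\sup_t\int e\,dr\,d\omega+\sup_{c}\int_{p_-=c}p_+(L\psi)^2\,dt\,d\omega
\les\int(p_-|\Lb\psi|+p_+|L\psi|)\,r|\chi F|\,dr\,d\omega\,dt.
\]
Apply the Cauchy--Schwarz inequality on time slices in the first term, and on cones in the second. Both terms are $\les\mathcal M^{1/2}(RD)^{1/2}\|\chi F\|_{L^2L^2}$, so $\mathcal M\les Ra^2$.

Next, $\int t'r^{-2}\psi^2dr\les\int p_-(\pa_r\psi)^2dr$. On $r\le t'/2$ this is Hardy's inequality. On $t'/2\le r<t'$ it follows from $\psi^2\le\log(t'/p_-)\int p_-(\pa_r\psi)^2dr$. Therefore
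\[
\int\big(p_-|\pa w|^2+t'|\tn w|^2+t'r^{-2}w^2\big)dx\les Ra^2.
\]
On the support of $w$ we have $\tau_-\les p_-$ and $t'\ge R/4$. With \eqref{good} and \eqref{huy}, this gives \eqref{A1}.

\emph{Step 3: proof of \eqref{A2}.} For type (II) use \eqref{LE0}. For type (I), the part of the support of $w$ in $r\le t/2$ lies in the cone $\{t-r\ge R/8,\ t\le t_1\}$, with $t_1=CR$. This cone contains no source, and it is the backward domain of determinacy of its top. Cut off the data of $w$ at time $t_1$, on the scale $R$, to $t_1-r\ge R/16$. By \eqref{A1} the resulting free wave has energy norm $O(a)$. It agrees with $w$ in the cone, so \eqref{LE0} applies.

\emph{Step 4: proof of \eqref{A3}.} For free waves we have
\begin{equation}\label{str}
\|W\|_{L^qL^\infty}\les\|\pa W(t_1)\|_{H^1}\qquad\text{for any }t_1.
\end{equation}
This follows from the Strichartz estimates \cite{KT} and Bernstein's inequality, since $1<3/2-1/q<2$.

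Let $W$ be the free wave that equals $w$ for $t\ge2R$. By \eqref{A1} and the conservation law above, $\|\jb x\pa\nabla^{\le3}W(0)\|_{L^2}\les Ra$. Since $ZW$ is free, \eqref{str} gives $\|ZW\|_{L^qL^\infty}\les Ra$. For a data piece $W=w$. For a source piece we have shown that
\[
F\mapsto Z\int_0^\infty\frac{\sin((t-t'')|\nabla|)}{|\nabla|}(\chi F)(t'')\,dt''
\]
maps $L^2H^3$ to $L^qL^\infty$ with norm $O(RD^{1/2})$. As $q>2$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the integral over $t''<t$. This is the first estimate in \eqref{A3}.

For type (II), the same argument with $\pa$ in place of $Z$, and \eqref{LE0} in place of \eqref{A1}, gives $\|\pa w\|_{L^qL^\infty}\les a$. The second estimate follows from \eqref{huy}.

For type (I), Duhamel's formula and \eqref{str} give $\|\pa w\|_{L^qL^\infty}\les(R/D)^{1/2}a$. This suffices where $\tau_-\les D$. Now let $4D\le U\les R$ be dyadic. In the cone $\{t-r\ge U,\ t\le t_1\}$, the function $\pa w$ agrees with the free wave obtained by cutting off its data at time $t_1$ to $t_1-r\ge U/2$. By \eqref{A1} and \eqref{str}, its $L^qL^\infty$ norm there is $O((R/U)^{1/2}a)$. Let $t_1\to\infty$ and sum over $U$.

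\emph{Step 5: proof of \eqref{A4}.} Sobolev embedding and \eqref{A1} give $|Zw|\les Ra$. By \eqref{good}, it remains to bound $f=\nabla w$ where $r\approx\tau$ and $r\ge1$. The trace inequality gives
\[
r\|f(r\cdot)\|_{H^1(S^2)}+\|f(r\cdot)\|_{H^2(S^2)}\les\|f\|_{H^2(\R^3)}+\|\Omega f\|_{H^2(\R^3)}\les Ra.
\]
Interpolate, and use $H^{1+\eta}(S^2)\subset L^\infty$.

\emph{Step 6: summation.} Let $\eta>0$ be small. Choose $q$ so close to $2$ that $\|\jb t^{-\eta}f\|_{L^2L^\infty}\les\|f\|_{L^qL^\infty}$. By \eqref{huy}--\eqref{A4}, the first five terms of $\|w\|_{X_\mu}$, and also $\|\jb t^{-\eta}\tau_-^\mu\pa w\|_{L^2L^\infty}$, are $O(R^{\mu+\eta}a)$. For the third term, note that $\tau\approx R$ on the support of $w$ in $r\le t/2$. These bounds can be summed when $\mu+\eta<\nu$.

Put $\sigma=\mu-1/2$. We now control $\pa u$ in $L^2L^\infty$ with the weight $\jb t^{-\kappa}\tau_-^\mu$. The $L^\infty L^\infty$ bound controls it with the weight $\tau^{\sigma-\kappa}$ as well. The geometric mean of these weights, with exponents $1-\sigma/2$ and $\sigma/2$, is $\gtrsim\tau^\kappa\tau_-^{1/2+\kappa}$. This proves \eqref{XY}.

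Finally, each piece is eventually free and has energy norm $O(R^{1/2-\nu})$, uniformly in $t$. These bounds are summable, which gives the last assertion.
\end{proof}

\section{Energy and local energy estimates}\label{sec3}

We fix the parameters as follows. Choose $0<\kappa_1\le\min(\kappa,(\rho-1)/4)$ with $\mu+\kappa_1<\min(\mu_0,\rho-1/2)$. Set
\[
\kappa_2=\min\Big(\frac{\kappa_1}2,\frac{\rho-2s}4\Big),\quad\eta=\frac{\kappa_2}4,\quad\nu=\mu+2\eta,\quad k=\ell+5,\quad n\ge1+\frac{3(k+3)}\eta .
\]

By the local theory, which uses \eqref{sym}, small Schwartz data give a unique smooth solution that is a Schwartz function of $x$. It exists at least for $t\le1$, and it continues as long as
\[
E:=\|\pa\pa^{\le n}u\|_{L^\infty L^2}^2
\]
stays small. The equation gives $\|\jb x^{\mu_0}\pa\pa^{\le n}u(0)\|_{L^2}\les\ep$. We assume that, for some $T\ge1$,
\begin{equation}\label{boot}
E^{1/2}+\|\Box u\|_{Y_\nu}\le\ep_1:=K\ep\ll1 .
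\end{equation}
The large constant $K$ is chosen in Subsection \ref{concl}. Implicit constants do not depend on it.

Let $F=\Box u$ and $\theta=(k+3)/(n-1)\le\eta/3$. On each unit cube of space-time,
\[
\|\pa^{\le k+3}F\|_{L^2}\les\|F\|_{L^2}^{1-\theta}\|F\|_{H^{n-1}}^\theta .
\]
On $\tau\approx R$ we have $\|F\|_{H^{n-1}}\les R^{1/2}\ep_1$ and $\tau^\nu d^{1/2}\les R^{3/2}$. Summing over cubes by H\"older's inequality, we find that $\pa^{\le k+3}F$ has $Y_\nu$ norm $O(R^{2\theta}\ep_1)$ in this region. Hence $\|\pa^{\le k+3}F\|_{Y_{\mu+\eta}}\les\ep_1$, and Proposition \ref{flat} gives
\begin{equation}\label{low}
\|\pa^{\le k}u\|_{X_\mu}\les\ep_1 .
\end{equation}
Put $W=\jb t^\kappa\tau_-^{1/2+\kappa}$ and $\G=\|W^{-1}\db\pa^{\le n}u\|_{L^2L^2}$. Since $\mu>1/2$, \eqref{low} implies
\begin{equation}\label{low2}
\|\db\pa^{\le2}u\|_{L^1L^\infty}+\|W\pa\pa^{\le2}u\|_{L^2L^\infty}\les\ep_1 .
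\end{equation}

\subsection{Estimate for the nonlinear terms}
Call $\X=X^\la\pa_\la+c$ \emph{admissible} if $|X|\les1$, $|c|\les\jb x^{-1}$, $|\pa c|\les\jb x^{-2}$, and
\[
\pa_\ga X^\la=\xi_\ga Y^\la+O(\tau_-/\tau)\qquad\text{with }Y\text{ bounded.}
\]

\begin{lemma}\label{cubic}
If $\X$ is admissible, $|\al|\le n$ and $T'\le T$, then
\[
\Big|\int_0^{T'}\!\!\int\pa^\al N(u)\cdot\X\pa^\al u\Big|\les\ep_1(E+\G^2).
\]
\end{lemma}

\begin{proof}
Let $v=\pa^\al u$ and $G^{\be\ga}_{IK}=Q^{I,\la\be\ga}_{JK}\pa_\la u^J$. Write $\pa^\al N(u)=G^{\be\ga}\pa_\be\pa_\ga v+\mathcal R$. Let $f=\db\pa^{\le1}u$ and $g=\pa\pa^{\le1}u$.

For the first term we use \eqref{div}. The boundary terms are $O(\ep_1E)$. By Lemma \ref{nf} and admissibility, each remaining term is bounded by
\[
C\big(|f||\pa v|+|g||\db v|\big)\big(|\pa v|+\jb x^{-1}|v|\big).
\]
By \eqref{low2} and Hardy's inequality, its integral is $O(\ep_1(E+\G E^{1/2}))$.

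It remains to show that $\|\mathcal R\|_{L^1L^2}\les\ep_1(E^{1/2}+\G)$. Lemma \ref{nf} bounds $\mathcal R$ by the terms of \eqref{Nbound} with $|\be|,|\ga|\le n$. By \eqref{good}, these are bounded by products $|\pa^{\be'}f||\pa^{\ga'}g|$ with $|\be'|+|\ga'|\le n-1$. On a unit cube of space-time, Moser's product inequality therefore gives
\[
\|\mathcal R\|_{L^2}\les\|f\|_{L^\infty}\|\pa\pa^{\le n}u\|_{L^2}+\|Wg\|_{L^\infty}\|W^{-1}\db\pa^{\le n}u\|_{L^2}.
\]
Sum the squares over the cubes in one time interval, and then sum over the intervals. The suprema in $t$ over unit intervals are controlled by \eqref{low2} and Sobolev's inequality in $t$. This gives the bound for $\mathcal R$.
\end{proof}

\subsection{Estimate for $\G$}

\begin{lemma}\label{ghost}
We have $\G^2\les E$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be bounded, with $\vartheta'(y)=\jb y^{-1-2\kappa}$. Let $\chi$ be a cutoff that vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$. Put
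\[
a=\jb t^{-2\kappa}\chi(r/\jb t)\,e^{\vartheta(r-t)}.
\]
Then $a\pa_t$ is admissible. For $v=\pa^\al u$ with $|\al|\le n$, we have
\[
\Box v=\pa^\al N(u)-h^{\be\ga}\pa_\be\pa_\ga v+O(\jb x^{-\rho}|\pa\pa^{\le n}u|).
\]
Multiply by $a\pa_tv$ and integrate. The left side gives boundary terms $O(E)$, the bulk term $\frac12a\vartheta'|\tn v|^2$, and errors $O(\jb t^{-1-2\kappa}|\pa v|^2)$. On the support of $a$ we have $\jb x^{-\rho}\les\jb t^{-\rho}$. So by \eqref{div}, the linear terms on the right contribute $O(E)$. By \eqref{good},
\[
W^{-2}|\db v|^2\les a\vartheta'|\tn v|^2+\jb t^{-1-2\kappa}|\pa v|^2 .
\]
Lemma \ref{cubic} now gives $\G^2\les E+\ep_1(E+\G^2)$.
\end{proof}

\subsection{Higher energy}

\begin{proposition}\label{high}
Under \eqref{boot} we have $E\les\ep^2$.
\end{proposition}

\begin{proof}
\emph{Case (a).} Let $B_j$ be the sum, over $|\al|=j$, of the left side of Lemma \ref{LEsmall} with $v=\pa^\al u$. The multiplier $\X_0$ is admissible. For $|\al|=j\le n$,
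\[
|[P,\pa^\al]u|\les\jb x^{-\rho}\big(\delta|\pa\pa^{\le j}u|+C|\pa\pa^{\le j-1}u|\big).
\]
Lemmas \ref{LEsmall}, \ref{cubic} and \ref{ghost} give
\[
B_j\les\ep^2+\ep_1E+\delta B_j+CB_j^{1/2}\sum_{i<j}B_i^{1/2}.
\]
The factor in front of $\delta$ depends only on $\rho$ and $n$. For small $\delta$, induction on $j$ gives $E\les\ep^2+\ep_1E$.

\emph{Case (c).} Now $\pa_t$ commutes with $P$, and $\sqrt{\det g}\,\pa_t$ is admissible. The energy identity and Lemmas \ref{cubic} and \ref{ghost} give
\[
\sum_{j\le n}\|\pa\pa_t^ju\|_{L^\infty L^2}^2\les\ep^2+\ep_1E.
\]
Sobolev embedding gives $\|\pa^{\le n-1}N(u)\|_{L^\infty L^2}\les E$. Apply the elliptic estimate
\[
\|\nabla^2w\|_{H^i}\les\|\Delta_gw\|_{H^i}+\|\nabla w\|_{L^2}
\]
to $\Delta_g\pa_t^ju=\pa_t^{j+2}u-\pa_t^jN(u)$, with $i=n-1-j$ and $j=n-1,\dots,0$ in turn. We obtain $E\les\ep^2+\ep_1E+E^2$.

In both cases the extra terms can be absorbed.
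\end{proof}

\section{Proof of the weighted estimate}

We keep the assumption \eqref{boot} and prove that
\begin{equation}\label{gain}
\|\Box u\|_{Y_{\nu+\eta}}\les\ep_1 .
\end{equation}
Let $H=\Box-P$. Let $\chi=\chi_0(\jb x/\jb t^{1/4})$, where $\chi_0$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put $H_c=\chi H$ and $H_o=(1-\chi)H$. Then
\[
\Box u=F_o+f,\qquad F_o=N(u)+H_ou,\qquad f=H_cu.
\]

\subsection{Away from the axis}
We claim that
\begin{equation}\label{outer}
\|\pa^{\le k-1}F_o\|_{Y_{\mu+\kappa_1}}\les\ep_1 .
\end{equation}
For the nonlinear term, \eqref{Nbound} and \eqref{low} give
\[
\|\pa^{\le k-1}N(u)\|_{Y_{\mu+\kappa}}\les\|\tau^\mu\db\pa^{\le k}u\|_{L^\infty L^2}\|\tau^\kappa\tau_-^{1/2}\pa\pa^{\le k}u\|_{L^2L^\infty}\les\ep_1^2 .
\]
For the linear term, $|\pa^{\le k-1}H_ou|\les\jb x^{-\rho}|\pa\pa^{\le k}u|$. In $r\ge t/2$ we have $\jb x\approx\tau$, and the contribution is at most
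\[
C\|\jb t^{\mu+\kappa_1-\rho}\|_{L^2_t}\|\tau_-^{1/2}\pa\pa^{\le k}u\|_{L^\infty L^2}\les\ep_1 .
\]
This uses $\mu+\kappa_1<\rho-1/2$, which is compatible with $\mu>1/2$ exactly when $\rho>1$. In $r\le t/2$ we have $\jb x\gtrsim\tau^{1/4}$ on the support of $1-\chi$. There
\[
\tau^{\mu+\kappa_1}d^{1/2}\jb x^{-\rho}\les\tau^\mu\jb x^{-1/2},
\]
so \eqref{low} applies again. This proves \eqref{outer}.

\subsection{Near the axis}
Here $H$ has no decay in time, and we use \eqref{LE2} instead. In this subsection $\|\cdot\|$ is the $L^2L^2$ norm. Let $R$ be large and dyadic. Let $\phi(t)=\phi_0(t/R)$, where $\phi_0$ equals $1$ on $[1,2]$ and is supported in $[1/2,4]$. We show that
\begin{equation}\label{core}
\|\jb x^s\phi f\|\les R^{-\mu-\kappa_2}\ep_1 .
\end{equation}

Since $s-\rho<-1/2$, \eqref{low} gives the weaker bound
\begin{equation}\label{f0}
\|\jb x^s\pa^{\le\ell+2}f\|_{L^2L^2(t\approx R)}\les R^{-\mu}\ep_1 .
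\end{equation}
Let $v=u-\Box^{-1}f$. It solves $\Box v=F_o$ with the data of $u$. By \eqref{outer} and Proposition \ref{flat}, $\|\pa^{\le\ell+1}v\|_{X_{\mu+\kappa_1/2}}\les\ep_1$. Hence
\begin{equation}\label{e1}
\|\jb x^s\pa^{\le\ell}(\phi H_cv)\|\les R^{-\mu-\kappa_1/2}\ep_1 .
\end{equation}

Put $\mathcal K=H_c\Box^{-1}$, $z=\Box^{-1}(\phi f)$ and $e=\phi H_cv+[\phi,\mathcal K]f$. From $f=H_cv+\mathcal Kf$ we get
\[
\phi f=e+H_cz,\qquad Pz=\phi f-Hz=e-H_oz.
\]
Since $2s<\rho$, \eqref{LE2} bounds $\|\jb x^sH_cz\|$ by $C\|\jb x^s\pa^{\le\ell}Pz\|$. Therefore
\begin{equation}\label{e0}
\|\jb x^s\phi f\|\les\|\jb x^s\pa^{\le\ell}e\|+\|\jb x^s\pa^{\le\ell}H_oz\|.
\end{equation}

The function $z$ vanishes for $t\le R/2$, so $H_oz$ is supported in $\jb x\gtrsim R^{1/4}$. The flat local energy estimate and \eqref{f0} give
\begin{equation}\label{e2}
\|\jb x^s\pa^{\le\ell}H_oz\|\les R^{-(\rho-2s)/4}\|\jb x^{-s}\pa\pa^{\le\ell+1}z\|\les R^{-\mu-(\rho-2s)/4}\ep_1 .
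\end{equation}

For the commutator we use the formula
\[
\Box^{-1}f(t,x)=\frac1{4\pi}\int f(t-|y|,x-y)\frac{dy}{|y|}.
\]
If both $(t,x)$ and $(t-|y|,x-y)$ lie in the support of $\chi$, then $|y|\les\jb t^{1/4}$. Also, $\phi(t)-\phi(t-|y|)$ and its derivatives are $O(|y|/R)$, and $[\phi,H_c]$ has coefficients $O(R^{-1}\jb x^{-\rho})$. Thus $[\phi,\mathcal K]f$ is supported in $t\approx R$, and
\[
|\pa^{\le\ell}[\phi,\mathcal K]f|\les\frac{\jb x^{-\rho}}R\int_{|y|\les R^{1/4}}\Big(1+\frac1{|y|}\Big)|\pa^{\le\ell+2}f|(t-|y|,x-y)\,dy.
\]
Minkowski's inequality and \eqref{f0} give
\begin{equation}\label{e3}
\|\jb x^s\pa^{\le\ell}[\phi,\mathcal K]f\|\les R^{-\mu-1/4}\ep_1 .
\end{equation}
Now \eqref{core} follows from \eqref{e1}--\eqref{e3}.

Since $\nu+\eta<\mu+\kappa_2$, we can sum \eqref{core} over large dyadic $R$. For bounded times we use \eqref{low}. This gives $\|f\|_{Y_{\nu+\eta}}\les\ep_1$, which together with \eqref{outer} proves \eqref{gain}.

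\subsection{Conclusion of the proof}\label{concl}
Let $R_0\ge1$. Use Proposition \ref{high} in the region $\tau\le R_0$ and \eqref{gain} in the region $\tau\ge R_0$. We get
\[
E^{1/2}+\|\Box u\|_{Y_\nu}\le CR_0^2\ep+CR_0^{-\eta}K\ep .
\]
Choose $R_0$ so that $CR_0^{-\eta}\le1/4$. Then choose $K\ge4CR_0^2$, and finally $\ep_0$ small in terms of $K$. The right side is then at most $\ep_1/2$.

For $T=1$, the energy estimate with the weight $\jb x^{\mu_0}$ gives \eqref{boot} once $K$ is large, because $\nu+1/2<\min(\rho,2\mu_0)$. By continuity, \eqref{boot} holds for all $T$, and the solution is global. The bounds in Theorem \ref{main} are Proposition \ref{high} and \eqref{low}. Scattering follows from Proposition \ref{flat}. \qed

\section{Sharpness}

\subsection{Proof of Theorem \ref{sharp}}
Since $\int^\infty dy/y=\infty$, there is $0\le a\in C_0^\infty((1,\infty))$ with $|a^{(i)}(y)|\le C_i\delta y^{-1-i}$ and $\int a>\pi/4$. For large $R$ let
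\[
g=\Theta^2m,\qquad\Theta=1+R^{-1}a(r/R)\cos2t.
\]
This metric satisfies the stated bounds. A radial function $\varphi=\psi/(r\Theta)$, with $\psi(t,0)=0$, solves $\Box_g\varphi=0$ if and only if
\[
\pa_t^2\psi-\pa_r^2\psi=V\psi,\qquad V=\Box\Theta/\Theta=-4R^{-1}a(r/R)\cos2t+O(R^{-2}).
\]

We look for $\psi=e^{\ga t/R}\sum_{j\text{ odd}}\psi_j(r)e^{ijt}$ with $\operatorname{Re}\ga>0$. With $z_j=ij+\ga/R$, the Dirichlet Green function of $z_j^2-\pa_r^2$ is
\[
(e^{-z_j|r-r'|}-e^{-z_j(r+r')})/(2z_j).
\]
In the variable $y=r/R$, the equation becomes $\psi=K_R(\ga)\psi$ in $\ell^2(L^2(J))$, where $J$ is a compact interval containing the support of $a$. The operators $K_R(\ga)$ are holomorphic in $\ga$. They are bounded in Hilbert--Schmidt norm, locally uniformly in $\ga$ and uniformly in large $R$. Up to $O(1/R)$ in that norm,
\[
(K_R\psi)_j(y)=\frac ij\sum_{\sigma,\sigma'=\pm}\int e^{-i\sigma jRy}G^{\sigma\sigma'}(y,y')e^{i\sigma'jRy'}a(y')(\psi_{j-2}+\psi_{j+2})(y')\,dy',
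\]
where
\[
G^{++}=1_{y>y'}e^{-\ga(y-y')},\quad G^{--}=1_{y<y'}e^{-\ga(y'-y)},\quad G^{+-}=-e^{-\ga(y+y')},\quad G^{-+}=0.
\]

For $l\ge2$, the trace of $K_R^l$ is an absolutely convergent sum of oscillatory integrals, indexed by signs and by closed paths $j_1,\dots,j_l$ with steps $\pm2$. By the Riemann--Lebesgue lemma, a term survives as $R\to\infty$ only if $\sigma_p'j_p=\sigma_{p+1}j_{p+1}$ for all $p$. This forces $j_{p+1}=-j_p=\pm1$ and $\sigma_{p+1}=-\sigma'_p$. Hence $\operatorname{tr}K_R^l\to\operatorname{tr}K_\infty^l$, where $K_\infty(\ga)$ acts on $(f_j^\sigma)_{j=\pm1,\,\sigma=\pm}$ by
\[
(K_\infty f)_j^\sigma(y)=\frac ij\sum_{\sigma'}\int G^{\sigma\sigma'}(y,y')\,a(y')f_{-j}^{-\sigma'}(y')\,dy'.
\]

We use the regularized determinant $\det_2$, see \cite[Chapter 9]{Si}. The function $\det_2(1-\zeta K)$ is entire in $\zeta$ and bounded by $\exp(|\zeta|^2\|K\|_{HS}^2/2)$. For small $\zeta$ it equals $\exp(-\sum_{l\ge2}\zeta^l\operatorname{tr}K^l/l)$. By Vitali's theorem, $\det_2(1-K_R(\ga))\to\det_2(1-K_\infty(\ga))$ locally uniformly in $\operatorname{Re}\ga>0$. The limit tends to $1$ as $\ga\to+\infty$. We show that it has a zero.

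The equation $f=K_\infty f$ is equivalent to
\[
(\ga\pm\pa_y)f_j^\pm=(i/j)\,a f_{-j}^\mp,\qquad f_j^+(0)=-f_j^-(0),\qquad f_j^-=0\text{ for large }y.
\]
For real $\ga\ge0$, let $A'=-\ga A+aB$ and $B'=\ga B-aA$, with $(A,B)=(e^{-\ga y},0)$ for large $y$. If $A(0)=B(0)$, then
\[
(f_1^+,f_{-1}^-,f_{-1}^+,f_1^-)=(A,-iB,iA,-B)
\]
is a non-zero solution. The angle $\theta=\arg(A+iB)$ vanishes for large $y$ and satisfies $\theta'=\ga\sin2\theta-a$. For $\ga=0$ we have $\theta(0)=\int a>\pi/4$. For large $\ga$ we have $\theta\le\pi/8$ everywhere. So $\theta(0)=\pi/4$ for some $\ga>0$, as required.

By Hurwitz's theorem, for large $R$ there are $\ga$ with $\operatorname{Re}\ga>0$ and $\psi\ne0$ with $\psi=K_R(\ga)\psi$. The Green function gains a factor $1/|j|$, so $\psi$ is smooth by iteration. It decays exponentially in $r$, together with its derivatives. Since $V=0$ near $r=0$, the function $\varphi$ is smooth on $\R^{1+3}$.

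We have $\varphi(t+2\pi,x)=e^{2\pi\ga/R}\varphi(t,x)$. After taking a real or imaginary part and choosing a sign, we get a real solution $\varphi$ with Schwartz data that is unbounded below for $t\ge0$. For small $\ep>0$, the function $u=-\log(1+\ep\varphi)$ solves $\Box_gu=g^{\al\be}\pa_\al u\pa_\be u$. Its data are $O(\ep)$, and it blows up in finite time. \qed

\subsection{Proof of Theorem \ref{slow}}
We use one part of the medium to turn some of the wave into a beam, and a more distant part to focus that beam. Fix $\sigma$ with $\rho-1<\sigma<1/4$.

\emph{Claim.} Let $w_0\ne0$ be a free wave with data in $C_0^\infty$. For large $R$ there is $h\in C_0^\infty(\{t>R,\ r>R\})$ with $|\pa^\ga h|\le C_\ga(w_0)\jb x^{-1-\sigma}$ and with the following property. The solution of $(1+h)\pa_t^2u=\Delta u$ that equals $w_0$ for $t\le R$ satisfies $t|\pa_tu|\gtrsim R^{1-4\sigma}$ at some point.

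The claim implies the theorem. After the support of $h$, the solution is again a non-zero free wave with compact support in $x$. So we can repeat the construction, each time later than all previous supports and points. Since $1+\sigma>\rho$, at the $i$-th step we can take $R$ so large that $|\pa^{\le i}h|\le\delta\jb x^{-\rho}$. The sum of these functions $h$ has the required properties.

We now prove the claim. The wave $w_0$ is supported in $|t-r|\les1$. It has the expansion $r^{-1}f(t-r,\omega)+O(r^{-2})$, which may be differentiated, with $f\ne0$; see \cite[Section 6.2]{Ho}. After a rotation, $f(\cdot,-e_1)\not\equiv0$. Let $\chi\ge0$ be a cutoff to a small neighbourhood of $(2,-2e_1)$, and put
\[
\chi_1=\chi(t/R,x/R),\qquad\varrho=R\chi_1(\pa_t^2w_0)^2.
\]
Then $|\pa^\ga\varrho|\les R^{-1}$ and $\iint\varrho\approx R^2$. Choose $\theta\in\{0,\pi/2\}$ with $\iint\varrho\cos^2(t-x^1-\theta)\ge\frac12\iint\varrho$. Define
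\[
h_1=R^{-\sigma}\chi_1\cos(t-x^1-\theta)\,\pa_t^2w_0,\qquad w_1=\Box^{-1}(h_1\pa_t^2w_0).
\]
The source of $w_1$ is $R^{-1-\sigma}\varrho\cos(t-x^1-\theta)$, and $w_1$ is supported in $|t-r|\les R$.

Let $T=R^3$, and let $\Sigma=\{T\le r\le2T,\ |\omega-e_1|\le c/R\}$ with $c$ small. Take $x\in\Sigma$ and $y$ in the spatial support of $\chi_1$. Then $|x-y|=r-y^1+O(c)$, and $\nabla_y(|x-y|+|y|)$ is close to $-2e_1$. So in the formula for $\Box^{-1}$ the integrand is supported on a set of measure $O(R^2)$. Hence, on $\Sigma$,
\[
|\pa^\ga w_1|\les R^{-\sigma}T^{-1}.
\]
The same formula and the choice of $\theta$ give
\[
\Big|\int\pa_t^2w_1\cos(t-r-\theta)\,dt\Big|=\Big|\int w_1\cos(t-r-\theta)\,dt\Big|\gtrsim R^{1-\sigma}T^{-1}.
\]
By the Cauchy--Schwarz inequality, $\int|\pa_t^2w_1|^2dt\gtrsim R^{1-2\sigma}T^{-2}$. Let $0\le\chi_2(x)\le1$ be a cutoff in $\Sigma$ with bounded derivatives and $\int\chi_2\approx T^3R^{-2}$. Then
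\[
\iint\chi_2|\pa_t^2w_1|^2\gtrsim TR^{-1-2\sigma}.
\]

Let $x_*=10Te_1$, and define
\[
p(t)=\Big(\frac RT\Big)^\sigma\int\chi_2(y)\,|\pa_t^2w_1|^2(t-|x_*-y|,y)\frac{dy}{4\pi|x_*-y|}\ge0 .
\]
This function is supported in $t=10T+O(R)$, and $\int p\gtrsim T^{-\sigma}R^{-1-\sigma}$. So $p(t_*)\gtrsim T^{-1}R^{1-4\sigma}$ for some $t_*$. Put
\[
h_2=(R/T)^\sigma\chi_2\cos(t+|x-x_*|-t_*)\,\pa_t^2w_1,\qquad w_2=\Box^{-1}(h_2\pa_t^2w_1).
\]
Then $w_2(t,x_*)=\cos(t-t_*)p(t)$. Both $h_1$ and $h_2$ satisfy the bounds in the claim.

For $a\in[0,1]^2$, let $u_a$ be the solution with $h=a_1h_1+a_2h_2$. Put $\Lambda(a)=u_a(t_*,x_*)-u_a(t_*+\pi,x_*)$. The support of $h_2$ comes after that of $h_1$, so
\[
\pa_{a_1}\pa_{a_2}\Lambda(0)=w_2(t_*,x_*)-w_2(t_*+\pi,x_*)\ge p(t_*).
\]
We have $\|\pa^\ga h_i\|_{L^1L^\infty}\les R^{-\sigma}$ for all $\ga$. Energy estimates and Sobolev embedding then give $|\pa_a^\al\Lambda|\les R^{-\sigma|\al|}$. So $\Lambda$ differs by $O(T^{-1})$ from its Taylor polynomial of a fixed degree at least $3/\sigma$. The coefficients of a polynomial of fixed degree are controlled by its supremum on $[0,1]^2$. Hence $|\Lambda(a)|\gtrsim T^{-1}R^{1-4\sigma}$ for some $a$. The mean value theorem proves the claim. \qed

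\section{Appendix: non-trapping manifolds}

For metrics with symbol-type decay the following estimate is well known, see \cite{MST}. We prove it under \eqref{H1}, by adapting the classical arguments.

\begin{proposition}
Let $g$ be a non-trapping Riemannian metric on $\R^3$ such that $P=\pa_t^2-\Delta_g$ satisfies \eqref{H1} with $1<\rho\le3/2$. Then \eqref{H3} holds with $\ell=0$ for every $s\in(1/2,\rho/2)$.
\end{proposition}

\begin{proof}
Norms here are $L^2(\R^3)$ norms. By causality and Plancherel's theorem in $t$, it suffices to prove
\begin{equation}\label{res}
\mathcal N:=\|\jb x^{-s}\nabla u\|+|\la|\|\jb x^{-s}u\|\les\mathcal F:=\|\jb x^sf\|
\end{equation}
whenever $u\in H^2$, $(-\Delta_g-\la^2)u=f$ and $0<\operatorname{Im}\la\le1$.

\emph{A convex function.} Let $\Phi=\Phi(r)$ vanish for $r\le A$, with $\Phi'=\exp(-(r-A)^{1-2s})$ for $r>A$. Then $\Phi''\ge(2s-1)r^{-2s}\Phi'$. The Hessian of $r$ for $g$ equals its Euclidean Hessian up to $O(r^{-\rho})$. Since $1<2s<\rho$, for large $A$ we have
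\[
\Hess_g\Phi\gtrsim\Phi'r^{-2s}g,\qquad|\Delta_g^2\Phi|\les\jb x^{-2s}.
\]
The operator $B=\nabla_g\Phi\cdot\nabla+\frac12\Delta_g\Phi$ is skew-symmetric for the Riemannian measure, and
\begin{equation}\label{vir}
\operatorname{Re}\jb{-\Delta_gv,Bv}=\int\Hess_g\Phi(\nabla_gv,\nabla_g\bar v)-\frac14\int(\Delta_g^2\Phi)|v|^2 .
\end{equation}

\emph{Large $\la$.} Pairing the equation with $u$ gives $|\operatorname{Im}\la^2|\|u\|\|\nabla u\|\les|\la||\jb{f,u}|\les\mathcal F\mathcal N$. Pairing it with $Bu$ and using \eqref{vir}, we get
\[
\|\jb x^{-s}\nabla u\|_{L^2(r\ge2A)}^2\les\mathcal F\mathcal N+|\la|^{-1}\mathcal N^2 .
\]
Pair the equation also with $\jb x^{-2s}u$, cut off to $r\ge2A$. This gives the same bound for $|\la|^2\|\jb x^{-s}u\|^2_{L^2(r\ge3A)}$.

Every geodesic starting in $r\le3A$ reaches $3A<r<4A$ within a bounded time. The semiclassical elliptic and propagation estimates \cite[Appendix E]{DZ} therefore give
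\[
\|\nabla u\|_{L^2(r\le3A)}+|\la|\|u\|_{L^2(r\le3A)}\les|\la|\|u\|_{L^2(3A\le r\le4A)}+\mathcal F+|\la|^{-1}\mathcal N.
\]
Together these bounds prove \eqref{res} for large $|\la|$.

\emph{Bounded $\la$.} Let $H=\Delta_g-\Delta$ and $p=f+Hu$. Then $u=R_0(\la)p$, where $R_0(\la)$ has the kernel $e^{i\la|x-y|}/(4\pi|x-y|)$. The flat resolvent estimates and the Cauchy--Schwarz inequality give
\[
\mathcal N+\|\jb x^{-s}\nabla^2u\|+\sup_x\jb x^{s-1/2}|u|\les\|\jb x^sp\|.
\]
So it suffices to show that $\|\jb x^sp\|\les\mathcal F$.

If this fails, there is a sequence with $\|\jb x^sp_i\|=1$, $\|\jb x^sf_i\|\to0$ and $\la_i\to\la$. The norm of $\jb x^sHu_i$ on $r\ge A'$ is $O(A'^{\,2s-\rho})$. By elliptic regularity, a subsequence of $u_i$ converges in $H^2_{loc}$. So $\jb x^sp_i$ converges in $L^2$, and the limits satisfy
\[
u=R_0(\la)p,\qquad p=Hu\ne0,\qquad(\Delta_g+\la^2)u=0.
\]
If $\operatorname{Im}\la>0$, then $u\in H^2$, which contradicts $-\Delta_g\ge0$. If $\la=0$, then $u$ is harmonic and tends to zero, so $u=0$.

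Let $\la\ne0$ be real. The equation shows that
\[
p=\pa_i\big((\sqrt{\det g}\,g^{ij}-\delta^{ij})\pa_ju\big)+\la^2(\sqrt{\det g}-1)u.
\]
Hence $\int p\bar u\,dx$ is real, and so $\hat p$ vanishes on the sphere of radius $|\la|$. For such $p$, Agmon's theorem \cite[Theorem 3.2]{Ag} states that $\jb x^{s'}p\in L^2$ with $s'>1/2$ implies $\jb x^{s'-1}\nabla^{\le2}u\in L^2$. Since $p=Hu$, each use of this raises $s'$ by $\rho-1$. Thus $u$ decays faster than any power.

Next we use the Carleman estimate \cite[Proposition 14.7.1]{Ho2}: for $w$ vanishing near $0$ and $\be>0$,
\[
\be^{1/2}\|r^\be w\|\les\mathcal A:=\|r^{\be+1}(\Delta+\la^2)w\|.
\]
Take $w=\chi(r/R)u$, where $\chi$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Take $\be=R^{5/4}$. The $H^2$ estimate for $\Delta$, applied to $r^\be w$, gives
\[
\|r^\be\nabla^{\le2}w\|\les(\be/R)^2\|r^\be w\|+R^{-1}\mathcal A\les R^{-1/8}\mathcal A.
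\]
The equation gives $\mathcal A\les\|r^\be\nabla^{\le2}w\|+(2R)^{\be+1}$. So $\mathcal A\les(2R)^{\be+1}$ for large $R$, and $\|u\|_{L^2(r\ge4R)}\les R\,2^{-R^{5/4}}$. Thus $u$ decays faster than any exponential.

Finally, for any $\be>0$, the function $v=e^{\be\Phi}u$ solves
\[
(-\Delta_g-\be^2|\nabla_g\Phi|^2-\la^2)v+2\be Bv=0.
\]
Pair this with $Bv$ and use \eqref{vir}. We obtain
\[
\be^2\int\Hess_g\Phi(\nabla_g\Phi,\nabla_g\Phi)|v|^2\le\frac14\int(\Delta_g^2\Phi)|v|^2 .
\]
For large $\be$ this gives
\[
\int_{r\ge2A}\jb x^{-2s}e^{2\be\Phi}|u|^2\les e^{2\be\Phi(2A)}\|u\|^2.
\]
Letting $\be\to\infty$, we find that $u=0$ for $r>2A$. By unique continuation $u=0$, which contradicts $p\ne0$.
\end{proof}

\end{document}
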